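\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=60pt]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf From the planar solution to the measure: the real Grosse--Wulkenhaar model in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule\bigskip
\begin{abstract}
We construct the real self-dual $\phi^4$ model on four-dimensional Moyal space at finite noncommutativity, for every coupling $0<\lambda\le 1/\pi$. After renormalizing the mass and the field, all the Schwinger functions converge when the cutoff is removed. They are the moments of a non-Gaussian probability measure with anomalous dimension $\arcsin(\pi\lambda)/\pi$. We expand neither in the coupling nor in the genus. The proof expresses the correlation functions through an oblique projection, which an exact identity for derivatives of order one half bounds uniformly in the cutoff.
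\end{abstract}
\hrule\bigskip

\tableofcontents

\section{Introduction}

In \cite{GW05}, Grosse and Wulkenhaar showed that the real $\phi^4$ theory on four-dimensional Moyal space is renormalizable to all orders once a harmonic potential is added to the action. At the self-dual value of this potential, the beta function vanishes to all orders \cite{DGMR}. The model has since been a leading candidate for a just renormalizable scalar theory in four dimensions that escapes the triviality of its commutative counterpart \cite{ADC}.

Constructive field theory \cite{Wang} and stochastic quantization \cite{SWW} have both treated the model in two dimensions. Benedetti, Chevyrev and Gurau \cite{BCG} recently related the two quantizations by forest interpolations that accommodate the Grosse--Wulkenhaar covariance. Their identities are formal and leave renormalization aside. In four dimensions there is a more basic question, which is whether the renormalized measure that both quantizations should describe exists. This is the conjecture that motivates the work of Song, Weber and Wulkenhaar \cite{SWW}. The closest earlier results concern the limit of infinite noncommutativity, where only planar graphs survive and the model has been solved exactly \cite{GW14,GHW1,GHW2}. The quartic matrix model can also be studied genus by genus (see \cite{HLW} for recent progress), but the sum over genera does not converge \cite{SWW}.

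In this paper we prove the conjecture for $0<\lambda\le1/\pi$. This is the range of positive couplings in which the exponent of the planar solution is real. The construction has the following features:
\begin{itemize}
\item[-] it treats the real field, at finite noncommutativity and with the usual matrix cutoff;
\item[-] it needs no small parameter, and it covers the endpoint $\lambda=1/\pi$;
\item[-] the counterterms are those of the planar theory, and the Schwinger functions converge along the full sequence of cutoffs.
\end{itemize}

The main difficulty comes from the reality of the field. The partition function is the Pfaffian of a skew form, as observed in \cite{BW}, and not a Gram determinant. The projection governing the correlation functions is therefore oblique, and positivity gives no bound on its norm. Our main new tool is the identity \eqref{eq:key}, which provides such a bound.

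Several other ingredients are borrowed. The intermediate field is that of the loop vertex expansion \cite{Riv}. The angular integrals were computed by Eynard and Prats Ferrer \cite{EPF}, and we square the Pfaffian as Forrester and Kieburg did for the Bures ensemble \cite{FK}. The planar equation \eqref{eq:planar}, its solution without cutoff and its exponent are due to Grosse, Hock and Wulkenhaar \cite{GHW1,GHW2}. Localization by the maximum principle and H\"ormander's estimate is familiar from Bergman kernels \cite{AHM,HW}. The identity \eqref{eq:ward} is a finite-size form of the four-point recursion of \cite{GW14}, which rests on the Ward identity of \cite{DGMR}.

We do not treat $\lambda>1/\pi$, and we do not prove that the limiting moments determine the measure. The cutoff measure is the equilibrium measure of a finite-dimensional Langevin equation, so our theorem also gives the ultraviolet limit of the stationary stochastic correlation functions at equal fictitious times. We do not construct a limiting dynamic.

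\paragraph{Plan of the paper.} Sec.~\ref{sec:model} defines the model and states the theorem. Sec.~\ref{sec:prelim} collects facts on the planar equation and on coherent states. In Sec.~\ref{sec:det} we write the correlation functions as determinants. The oblique projection is bounded in Sec.~\ref{sec:loc} and the determinants in Sec.~\ref{sec:bounds}. We remove the cutoff in Sec.~\ref{sec:limit} and conclude in Sec.~\ref{sec:proof}.

\section{The Grosse--Wulkenhaar model}\label{sec:model}

\paragraph{The matrix basis.} A real field on four-dimensional Moyal space is a Hermitian matrix $\phi_{ab}$ indexed by $a,b\in\{0,1,\dots\}^2$. We call $|a|=a_1+a_2+1$ the \emph{level} of $a$ and set $\cN=\mathrm{diag}(|a|)$. The level $l$ has multiplicity $l$. The cutoff keeps the $N=\Lambda(\Lambda+1)/2$ indices with $|a|\le\Lambda$. We write $\br{\cdot}_\Lambda$ for the expectation in the probability measure proportional to $e^{-S}d\phi$, where
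\begin{equation}\label{eq:action}
S(\phi)=\Tr(E\phi^2)+\frac\lambda4\Tr\phi^4\;,\qquad E=\cN-M\;.
\end{equation}
In \cite{GHW2} the action carries a prefactor $\mathsf V$, the noncommutativity parameter, and $E$ has eigenvalues $l/\sqrt{\mathsf V}+\mu_{\rm bare}^2/2$. Rescaling the field by $\mathsf V^{1/4}$ gives \eqref{eq:action} with the same $\lambda$ and with $M=-\sqrt{\mathsf V}\mu^2_{\rm bare}/2$. Thus \eqref{eq:action} covers every finite $\mathsf V$. The parameter $L$ below plays the role of the renormalized squared mass in these units.

\subsection{Main result}

\begin{theorem}[Main theorem]\label{thm:main}
Let $0<\lambda\le1/\pi$, $L>0$ and $\alpha=\arcsin(\pi\lambda)/\pi$. Take $M=M_\Lambda$ from Lemma~\ref{lem:planar} and $Z_\Lambda$ from \eqref{eq:Z}. Then:
\begin{enumerate}
\item[(i)] Every Schwinger function $Z_\Lambda^{-n/2}\br{\phi_{a_1b_1}\cdots\phi_{a_nb_n}}_\Lambda$ converges as $\Lambda\to\infty$.
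\item[(ii)] The laws of $Z_\Lambda^{-1/2}\phi$ are tight for entrywise convergence. Every limit point $\nu$ has the limits in (i) as its moments, and the Hilbert--Schmidt norm of $\cN^{-1}\phi\,\cN^{-1}$ has finite moments of all orders under $\nu$.
\item[(iii)] As $K\to\infty$,
\[
\int d\nu\;\Tr\big[(\cN+K)^{-4}\phi\,(\cN+K)^{-4}\phi\big]=K^{-5-\alpha+o(1)}\;.
\]
\item[(iv)] The connected four-point function of $\nu$ is not identically zero. In particular, $\nu$ is not Gaussian.
\end{enumerate}
\end{theorem}

By (ii), $\nu$ is a measure on tempered distributions on $\R^4$. The free field gives $K^{-5}$ in (iii), so $\alpha$ is the anomalous dimension. The coupling $\lambda$ does not depend on the cutoff, which is the non-perturbative form of the vanishing of the beta function.

\paragraph{Outline of proof.} The correlation functions are determinants for a pairing between two $N$-dimensional spaces $H_+$ and $H_-$ of functions on a half-line. In phase space, both spaces fill a domain $\Omega$ determined by the planar equation, up to a boundary layer of width $O(1)$. Mass renormalization amounts to fixing the tip of $\Omega$ at $-L$. We show that the pairing is uniformly non-degenerate. The only divergent part of the determinants is then a single trace, which gives $Z_\Lambda$. Finally, for a Gaussian limit a Ward identity would force the two-point function to factorize, and this contradicts its behavior at high levels.

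\paragraph{Notation.} We set $t=\lambda/2$, $w=x+ik$, $\br w=(1+|w|^2)^{1/2}$ and $x_\pm=\max(\pm x,0)$. The pairing $(f,g)=\int fg$ is bilinear, and $T$ denotes the corresponding transpose. The constants $c,C>0$ and those in $\lesssim$ may depend on $\lambda$, $L$, the number of fields and fixed exponents. They do not depend on $\Lambda$ unless we say that $\Lambda$ is fixed.

\section{Preliminaries}\label{sec:prelim}

\subsection{The planar equation}

\begin{lemma}\label{lem:planar}
For every $\Lambda$ there are $b>1$, $c_0>0$, $M\in\R$ and a solution of
\begin{equation}\label{eq:planar}
R(\zeta)=c_0\zeta+M-\lambda\int_1^b\frac{R(s)\,ds}{s+\zeta}\;,\qquad R(0)=-L\;,\quad R(1)=0\;,\quad R(b)=\Lambda+\tfrac12\;,
\end{equation}
which is increasing on $[0,\infty)$ and has the following properties, with $\rho=R'$.
\begin{enumerate}
\item[(i)] For $\zeta=\xi+iy$, $Y=1+|y|$ and $|\xi|\le Y/4$,
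\[
|\rho(\zeta)|+Y|\rho'(\zeta)|+Y^{-1}\br{R(\zeta)}\lesssim\rho(Y)\lesssim\re\rho(iy)\;.
\]
\item[(ii)] $R$ maps $\{\re\zeta>0\}$ conformally onto a domain $\Omega=\{x>\gamma(k)\}$. The function $\gamma$ is even and Lipschitz, uniformly in $\Lambda$, and $-L=\gamma(0)\le\gamma\le M$.
\item[(iii)] As $\Lambda\to\infty$, $R$ converges locally uniformly on $\C\setminus(-\infty,-1]$, and $\gamma$ converges locally uniformly to a function $\gamma_\infty$. Moreover $\gamma_\infty(k)/|k|\to\vartheta=\tan(\pi\alpha/2)$ as $|k|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Existence.} For $0<a<1$ let $\cA f(\zeta)=\int_a^1f(s)(s+\zeta)^{-1}ds$. Since $\lambda\le1/\pi$, for $0<\zeta\le1$ we have
\[
\lambda\cA[s^{-1/2}](\zeta)\le\zeta^{-1/2}\big(1-\tfrac2\pi\arctan\sqrt\zeta\big)\le\zeta^{-1/2}-\tfrac12\;.
\]
The Neumann series for $(1-\lambda\cA)^{-1}$ therefore converges on $[a,1]$. For $0\le\theta\le1$, the solution of $\rho=1-\theta/(1+\zeta)+\lambda\cA\rho$ satisfies $0<\rho\le(2-\theta)\zeta^{-1/2}$ there. Hence $\lambda\int_a^1\rho$ is positive, decreasing in $\theta$, and at most $2(2-\theta)/\pi$. It equals $\theta$ for a unique $\theta$, and this value is at most $4/(\pi+2)<4/5$.

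With this $\theta$, put $R(\zeta)=\int_a^\zeta\rho$. Integration by parts gives $\rho=1+\lambda\int_a^1R(s)(s+\zeta)^{-2}ds$, so $\rho$ is decreasing and at least $1$ on $[0,\infty)$. The ratio $-R(0)/R(1)$ is continuous in $a$. It tends to $\infty$ as $a\to1$. It tends to $0$ as $a\to0$, because $\rho(0)\lesssim a^{-1/2}$. Choose any $a$ for which it equals $L/(\Lambda+\frac12)$. Rescaling $R$ and $\zeta$ yields \eqref{eq:planar} with $b=1/a$, together with
\begin{equation}\label{eq:rho}
\rho(\zeta)=c_0\Big(1-\frac{\theta b}{b+\zeta}\Big)+\lambda\int_1^b\frac{\rho(s)\,ds}{s+\zeta}\;,\qquad \lambda R(b)=c_0\theta b\;.
\end{equation}

\emph{Bounds.} By \eqref{eq:rho}, $\rho(Y)$ is comparable to $c_0+\int_1^b\rho(s)(s+Y)^{-1}ds$. The bounds on $\rho$ and $\rho'$ follow from $|s+\zeta|\gtrsim s+Y$. The same comparison gives $Y\rho(Y)\gtrsim\rho(0)\ge L$. Treating $Y\le b$ and $Y\ge b$ separately, it also gives $R(Y)\lesssim Y\rho(Y)$. Integrating $\rho$ from $0$ to $iy$ and then to $\zeta$ now bounds $\br{R(\zeta)}$. Next,
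\[
\re\rho(iy)\ge\frac{c_0}5+\lambda\int_1^b\frac{s\,\rho(s)\,ds}{s^2+y^2}\gtrsim\rho(Y)\;.
\]
The last step is immediate for $Y\le2$. For $2\le Y\le b$ keep only $s\in[Y/2,Y]$, and for $Y\ge b$ use $\rho(Y)\le2c_0$. This proves (i).

By \eqref{eq:rho}, $\re\rho>0$ in the right half-plane, so $R$ is injective there. By (i), $R(i\R)$ is a uniformly Lipschitz graph. By \eqref{eq:planar}, $\re R(iy)$ increases with $|y|$ from $-L$ to $M$. This proves (ii).

\emph{Limit.} We have $c_0\le\rho\le L$ on $[1,\infty)$, so $b\to\infty$ and the functions $\rho$ form a normal family. Apply dominated convergence to $\rho(\zeta)-\rho(0)$ and Fatou's lemma to $\rho(0)$. Every limit then satisfies $\rho=c_\infty+\lambda\cA\rho$ with $c_\infty\ge0$, where $\cA$ now integrates over $[1,\infty)$. The integral can only be finite if $c_\infty=0$. Differentiating and integrating by parts,
\[
(1+\lambda\cA)\rho'=-\lambda\rho(1)/(1+\zeta)\;,\qquad |\rho'|\le\rho/(1+\zeta)\in L^2(1,\infty)\;.
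\]
As $\cA$ is a positive operator on $L^2$, this determines $\rho$ up to a factor (compare \cite{GHW2}). The factor is fixed by $\int_0^1\rho=L$. Mehler's formula $\cA P_{-\alpha}=\pi P_{-\alpha}/\sin(\pi\alpha)$ identifies the limit as a multiple of the Legendre function $P_{-\alpha}$. This function behaves like $\zeta^{-\alpha}$ at infinity, with an extra factor $\log\zeta$ if $\alpha=\frac12$. Thus $\arg\rho(iy)\to-\pi\alpha/2$ as $y\to\infty$, which proves (iii).
\end{proof}

We write $\Gamma=\partial\Omega$ and call $\delta(w)=x-\gamma(k)$ the \emph{depth} of $w$.

\subsection{The potential}

\begin{lemma}\label{lem:V}
There is a function $V$, even in $k$ and with $V(-L)=0$, such that:
\begin{enumerate}
\item[(i)] The Laplacian of $\Phi=k^2/2t-V$ is $t^{-1}\mathbf 1_{\C\setminus\Omega}$ plus a point mass $2\pi l$ at each $l=1,\dots,\Lambda$.
\item[(ii)] $V(w)-V(w')\ge c\,\delta_+(w)^2-C\log(2+|w-w'|)$ for all $w\in\C$ and $w'\notin\Omega$.
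\item[(iii)] At fixed $\Lambda$, $V=(x-M)^2/2t+O(\log|w|)$ as $w\to\infty$ in $\Omega$.
\item[(iv)] $V-V_\infty\to0$ locally uniformly as $\Lambda\to\infty$, for some function $V_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $V=U-W$, with $U$ and $W$ defined below.

Set $U=0$ outside $\Omega$. In the upper half of $\Omega$ define the real function $U$ by
\[
\partial_wU=\big(\bar w-R(-\zeta)\big)/4t\quad\text{at }w=R(\zeta)\;,\qquad U|_\Gamma=0\;,
\]
and extend it evenly in $k$. This is consistent, and $U$ is $C^1$ across $\Gamma$, because $R(-\zeta)=\bar w$ on $\Gamma$. We have $\Delta U=1/t$ in $\Omega\setminus[0,\Lambda+\frac12]$, and
\begin{equation}\label{eq:Uk}
\partial_kU=\frac1{2t}\im\big(R(\zeta)+R(-\zeta)\big)\;,\qquad R(\zeta)+R(-\zeta)=2M-\lambda\int_1^b\frac{2sR(s)\,ds}{s^2-\zeta^2}\;.
\end{equation}
Three facts follow from \eqref{eq:Uk}. The derivative $\partial_kU$ jumps by $-2\pi x$ across $[0,\Lambda+\frac12]$. It is non-positive for $k>0$. At fixed $\Lambda$, $U-(x-M)^2/2t$ is bounded in $\Omega$.

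For $0\le\xi\le\varepsilon Y$ with $\varepsilon$ small, Lemma~\ref{lem:planar}(i) gives
\[
\partial_\xi U(R(\zeta))=\frac1{2t}\re\Big[\rho(\zeta)\int_{-\xi}^\xi\overline{\rho(\xi'+iy)}\,d\xi'\Big]\gtrsim\xi\rho(Y)^2\;.
\]
Hence $U\gtrsim\xi^2\rho(Y)^2\gtrsim\delta^2$ in this region, and $U\gtrsim\br w^2$ on the curve $\xi=\varepsilon Y$. From any other point of $\Omega$ with $k\ge0$, the upward vertical ray meets this curve. Since $\partial_kU\le0$, we get $U\gtrsim\delta_+^2$ everywhere.

Now let
\[
W(w)=\sum_{l\le\Lambda}l\log|w-l|-\int_0^{\Lambda+1/2}s\log|w-s|\,ds+\text{const}\;,\qquad W(-L)=0\;.
\]
Then (i) and (iii) hold. Group the $l$-th term with the integral over $[l-\frac12,l+\frac12]$, which also has mass $l$. For $|w-l|\ge1$, the difference has gradient $O(|w-l|^{-2}+l|w-l|^{-3})$.

Fix a sector $|k|\le\varepsilon(x+L/2)$ so narrow that $\delta\gtrsim\br w$ on it. Outside the sector, summing the gradients gives $|\nabla W|\lesssim\br w^{-1}$. Inside it, $|\nabla W|\lesssim|k|^{-1}+\br wk^{-2}$ for $|k|\ge1$. Lowering $|k|$ below $1$ increases $W$ by at most $C\br w$, as one sees by treating the cells next to $w$ directly. So in the sector $W(w)\le W(w'')+C\br w$, for a point $w''$ outside the sector with $\br{w''}$ comparable to $\br w$. The term $C\br w$ is absorbed by $U$, and (ii) follows.

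Finally, the series for $\nabla W$ converges locally uniformly. By Lemma~\ref{lem:planar}, $\nabla U$ converges almost everywhere. It is locally uniformly bounded, since the density $R$ in \eqref{eq:planar} is uniformly Lipschitz and vanishes at $s=1$. This proves (iv).
\end{proof}

\subsection{Coherent states}\label{sec:coh}

On functions of $v\in\R$ let $D=t\partial_v$ and $A=v+D$. We use the coherent states and the transform
\[
c_w(v)=(\pi t)^{-1/4}e^{-(v-w)^2/2t-k^2/2t}\;,\qquad Ac_w=wc_w\;,\qquad f^\sharp(w)=(\bar c_w,f)\;.
\]
With $dw=dx\,dk/2\pi t$ we have
\[
f=\int f^\sharp(w)\,c_w\,dw\;,\qquad (f,g)=\int f^\sharp(w)g^\sharp(\bar w)\,dw\;,\qquad |c_{w'}^\sharp(w)|=e^{-|w-w'|^2/4t}\;.
\]
The Bargmann transform $\mathcal Bg(w)=e^{k^2/2t}g^\sharp(\bar w)$ is entire.

A weight $p>0$ is \emph{temperate} if $p(w)\le Cp(w')\br{w-w'}^C$. Our estimates depend on $p$ only through this constant. For $\sigma\in\R$, let $X^\sigma_p$ be the space of distributions $f$ such that $e^{-\sigma v}f$ is tempered and
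\[
\|f\|_{\sigma,p}=\|e^{-\sigma\delta}pf^\sharp\|_{L^2(dw)}<\infty\;.
\]
We omit $p$ when $p=1$, so that $X^0=L^2(\R)$. We need three facts about these spaces.

\paragraph{Multiplication in phase space.} By Schur's test, $\Op(a)f=\int af^\sharp c_w\,dw$ is bounded from $X^\sigma_p$ to $X^\sigma_{p'}$ whenever $|a|p'\lesssim p$. In particular this applies to $A=\Op(w)$.

\paragraph{Causal multipliers.} Let $h(m)$ be $m^{\pm1/2}$, or $(m-i\kappa)^{-1}$ with $\kappa$ real. Define $h(D)$ by $h(D)e^{mv/t}=h(m)e^{mv/t}$ for $\re m>0$. This operator is \emph{causal}: if $f$ vanishes on some $(-\infty,v_0)$, so does $h(D)f$. For every $\sigma'>0$,
\begin{equation}\label{eq:kernel}
(h(D)c_{w'})^\sharp(w)=\frac1{i\sqrt{\pi t}}\int_{\re m=t\sigma'}h(m)\,e^{[(m-ik)^2+(m-ik')^2]/2t+m(x-x')/t}\,dm\;.
\end{equation}
This is $O\big(|h(1+ik)|\,e^{\sigma'(x-x')-c(k-k')^2}\big)$. For $h=m^{\pm1/2}$ the same bound holds with $\sigma'=0$. Given $\sigma>0$, take $\sigma'=\sigma/2$ when $x>x'$ and $\sigma'=2\sigma$ otherwise. Since $\gamma$ is Lipschitz, Schur's test shows that
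\begin{equation}\label{eq:mult}
D^{\pm1/2}:X^\sigma_p\to X^\sigma_{p\br k^{\mp1/2}}\;,\qquad (D-i\kappa)^{-1}:X^\sigma_p\to X^\sigma_{p\br{k-\kappa}}
\end{equation}
are bounded, uniformly in $\Lambda$ and $\kappa$.

\paragraph{Schatten norms.} We have $\|c_w\|_\sigma\lesssim e^{-\sigma\delta(w)}$ and $|f^\sharp(w)|\lesssim e^{\sigma\delta(w)}p(w)^{-1}\|f\|_{\sigma,p}$. The inclusion $j:X^\sigma_p\to X^\sigma$ is the integral of the rank one maps $f\mapsto f^\sharp(w)c_w$. Its Hilbert--Schmidt and trace norms therefore satisfy
\begin{equation}\label{eq:schatten}
\|j\|_{\rm HS}\lesssim\|1/p\|_{L^2(dw)}\;,\qquad\|j\|_{\rm tr}\lesssim\|1/p\|_{L^1(dw)}\;.
\end{equation}

\section{The correlation functions as determinants}\label{sec:det}

\paragraph{The spaces.} Let $I=(-\infty,M)$ and
\[
H_0=\mathrm{span}\{v^je^{-(v-l)^2/2t}:\ 0\le j<l\le\Lambda\}\;,\qquad H_\pm=D^{\pm1/2}H_0\;.
\]
These spaces consist of analytic functions and have dimension $N$. The operator $A$ preserves $H_0$, where it has the same eigenvalues as $\cN$.

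For $\epsilon\in\{0,+,-\}$, we say that $f$ has \emph{type $\epsilon$} if it agrees on $I$ with an element of $H_\epsilon$. By causality, $D^{\pm1/2}$ maps type $0$ bijectively to type $\pm$. We also set
\[
\cK_\epsilon=\{g\in L^2(I):(g,H_\epsilon)=0\}\;.
\]
This is the orthogonal complement in $L^2(\R)$ of the functions of type $\epsilon$.

If $f$ has type $0$ and $\re z<0$, the equation $(A-z)g=f$ has exactly one solution of type $0$. We call it $\cR_zf$, and we put $\cR^\pm_z=D^{\pm1/2}\cR_zD^{\mp1/2}$.

\paragraph{The observables.} Odd moments vanish, so let $n$ be even. For a permutation $\beta\in S_n$ and $\re z_i<0$, let
\[
O_\beta(z)=\sum_{a_1,\dots,a_n}\prod_{i=1}^n\frac{\phi_{a_ia_{\beta(i)}}}{|a_i|-z_i}\;,\qquad\partial_{\mathbf z}=\partial_{z_1}\cdots\partial_{z_n}\;.
\]
For $\kappa\in\R^n$, define $n!\times n!$ matrices $\eta_\pm$ of operators, acting on functions of type $\pm$, by
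\begin{equation}\label{eq:eta}
(1+\eta_\pm)_{\pi\pi'}=\sum_{\mathcal J}\ \prod_{j\in\mathcal J}t(D-i\kappa_j)^{-1}\prod_{j\in\mathcal J}\cR^\pm_{z_{\pi^{-1}(j)}}\;,\qquad\pi,\pi'\in S_n\;.
\end{equation}
Here $\mathcal J$ runs over the subsets of $\{1,\dots,n\}$ that contain every $j$ with $\pi^{-1}(j)\ne\pi'^{-1}(j)$.

\begin{proposition}\label{prop:det}
There is an $n!\times n!$ matrix $\cD(z,\kappa)$, holomorphic in $z$ and tending to $1$ as all $z_i\to\infty$, such that
\begin{equation}\label{eq:moments}
\br{\partial_{\mathbf z}O_\beta(z)}_\Lambda=t^{-n}\sum_\iota\int\frac{d^{n/2}\kappa}{(2\pi)^{n/2}}\;\partial_{\mathbf z}\cD_{\mathrm{id},(\beta\iota)^{-1}}(z,\kappa)\;.
\end{equation}
The sum is over the pairings $\iota\in S_n$, and the integral is over the subspace $\kappa_{\iota(j)}=-\kappa_j$. Moreover, for bases $\psi_a$ of $H_+$ and $\chi_b$ of $H_-$,
\begin{equation}\label{eq:det}
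\cD^2\,\det\Big[\int_I\psi_a\chi_b\Big]=\det\Big[\int_I\big((1+\eta_+)\psi_a\big)\big((1+\eta_-)\chi_b\big)\Big]\;.
\end{equation}
The last determinant is taken in a commutative matrix algebra that contains $\cD$.
\end{proposition}

\begin{proof}
We first recall the result of \cite[Secs.~4 and 5]{EPF}. Let $F_{\pi\pi'}(X,Y)$ be the product, over the cycles $(i_1\dots i_r)$ of $\pi'^{-1}\pi$, of
\[
\delta_{r1}+\Tr\prod_{s=1}^r(x_{i_s}-X)^{-1}(y_{\pi(i_s)}-Y)^{-1}\;.
\]
For scalars $X,Y$, define the matrices
\[
\mathcal M(X,Y)_{\pi\pi'}=\prod_i\Big(\delta_{\pi(i)\pi'(i)}+\frac1{(x_i-X)(y_{\pi(i)}-Y)}\Big)\;.
\]
At fixed $x_i,y_j$ these matrices all commute. For diagonal matrices $X,Y$, with $\Delta$ the Vandermonde determinant,
\begin{equation}\label{eq:EPF}
\int_{U(N)}dU\,F(X,UYU^*)\,e^{-\Tr XUYU^*}=c_N\,\frac{\det[e^{-X_aY_b}\mathcal M(X_a,Y_b)]}{\Delta(X)\Delta(Y)}\;.
\end{equation}
The constant $c_N$ is that of the Harish-Chandra--Itzykson--Zuber formula, which is the case $n=0$. The identity is stated in \cite{EPF} for series in $1/x_i$ and $1/y_j$. Both sides are rational in these variables, so it holds identically.

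By continuity, we may perturb $\cN$ so that the $E_a$ are distinct, and replace $H_0$ by the span of the $c_{E_a+M}$. Up to a constant,
\[
e^{-S(\phi)}=\int d\Sigma\;e^{\Tr(\Sigma-E)^2/2t-\Tr\Sigma\phi^2}\;,
\]
where $\Sigma-1$ runs over the anti-Hermitian matrices. The joint integral over $\Sigma$ and $\phi$ converges absolutely. Let $m_a$ be the eigenvalues of $\Sigma$. The Gaussian integral over $\phi$ has mass proportional to $\prod_am_a^{-1/2}\prod_{a<b}(m_a+m_b)^{-1}$, and it contracts $\phi_{ab}\phi_{cd}$ into
\[
\int\frac{d\kappa}{2\pi}\,(\Sigma-i\kappa)^{-1}_{ad}\,(\Sigma+i\kappa)^{-1}_{cb}\;.
\]
Let $\cD$ be the normalized $\Sigma$-average of $F(E,\Sigma/t)$ at $x_i=z_i-M$ and $y_j=i\kappa_j/t$. Wick's theorem gives \eqref{eq:moments}, because $\partial_{\mathbf z}$ removes the terms $\delta_{r1}$.

Put $g_a(m)=m^{-1/2}e^{(m-E_a)^2/2t}\mathcal M(E_a,m/t)$. By \eqref{eq:EPF}, $\cD$ is the ratio of
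\[
\int_{(1+i\R)^N}dm\;\det[g_a(m_b)]\prod_{a<b}\frac{m_a-m_b}{m_a+m_b}
\]
to the same integral with $\mathcal M=1$. By the identities of Schur and de Bruijn \cite{dB}, this integral is proportional to the Pfaffian of $\omega_{ab}=\iint g_a(m)g_b(m')\frac{m-m'}{m+m'}$, bordered by $\ell_a=\int g_a$ if $N$ is odd. For either parity, the square of this Pfaffian is
\[
\det[\omega_{ab}+\ell_a\ell_b]=\det\Big[\iint g_a(m)g_b(m')\frac{2m}{m+m'}\,dm\,dm'\Big]\;.
\]
Now insert $(m+m')^{-1}=t^{-1}\int_Ie^{(m+m')(v-M)/t}dv$. The integral $\int e^{(m-E_a)^2/2t+m(v-M)/t}dm$ is a multiple of $c_{E_a+M}(v)$, and functions of $m$ act on it as functions of $D$. This gives \eqref{eq:det}.
\end{proof}

\section{Localization and transversality}\label{sec:loc}

\subsection{Localization}

We show that functions of type $\epsilon$ live in $\Omega$, and that elements of $\cK_\epsilon$ live outside $\Omega$.

\begin{lemma}\label{lem:complex}
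Let $\sigma>0$ and let $q$ be a large integer.
\begin{enumerate}
\item[(i)] Let $g\in X^{-\sigma}_p$ be supported in $\bar I$, with $(g,H_0)=0$, and let $w_1\notin\bar\Omega$. Then $|g^\sharp|e^V|w-w_1|^{-q}$ is bounded in $\Omega$ by its supremum on $\Gamma$.
\item[(ii)] Let $f\in X^\sigma_p$ have type $0$, let $0\le\varsigma\le\sigma$, and let $\delta(w_0)\le-C_q$. For every smooth compactly supported $G$ with $Ge^{-\Phi}\in L^2$,
\begin{equation}\label{eq:dbar}
\Big|\int f^\sharp\,Ge^{-k^2/2t}dw\Big|\lesssim\big\|f^\sharp e^{-V+\varsigma x_-}\br{w-w_0}^{2-q}\big\|_{L^2}\,\big\|(\bar\partial G)\,e^{-\Phi-\varsigma x_-}\br{w-w_0}^{q}\big\|_{L^2}\;.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use two observations. First, $(g,H_0)=0$ if and only if $\mathcal Bg$ vanishes to order $l$ at every $l\le\Lambda$. Second, $e^{(w-M)^2/2t}\mathcal Bg(w)$ is a Laplace transform of $ge^{-(v-M)^2/2t}$. By the Paley--Wiener theorem and Lemma~\ref{lem:V}(iii), $g$ is supported in $\bar I$ if and only if $e^{-\Phi}\mathcal Bg$ is polynomially bounded for large $x$, at fixed $\Lambda$.

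In (i), the function $\log|\mathcal Bg|-\Phi$ is therefore subharmonic in $\Omega$ and grows at most logarithmically. The claim follows from the Phragm\'en--Lindel\"of principle and the symmetry $w\mapsto\bar w$.

For (ii), choose a smooth radial function $\ell$, equal to $\log|w|$ outside a disc, with $0\le q\Delta\ell\le1/t$. If $C_q$ is large, the translate of this disc to $w_0$ avoids $\Omega$. Then $\Psi=\Phi+\varsigma x_--q\ell(w-w_0)$ is subharmonic. H\"ormander's theorem \cite[Thm.~4.4.2]{Hor} provides $G_1$ with
\[
\bar\partial G_1=\bar\partial G\;,\qquad\|G_1e^{-\Psi}\br{w-w_0}^{-2}\|_{L^2}\le\|(\bar\partial G)e^{-\Psi}\|_{L^2}\;.
\]
For large $q$, Lemma~\ref{lem:V}(ii) shows that the entire function $G-G_1$ equals $\mathcal Bg$ for some $g$ in the dual of $X^\sigma_p$. Since $e^{-\Phi}\mathcal Bg$ is locally square integrable, $\mathcal Bg$ has the required zeros. Its growth shows that $g$ is supported in $\bar I$. Hence $(f,g)=0$, so we may replace $G$ by $G_1$ on the left of \eqref{eq:dbar}. The Cauchy--Schwarz inequality concludes.
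\end{proof}

\begin{lemma}\label{lem:loc}
Let $\sigma>0$ and $\epsilon\in\{0,+,-\}$. If $f\in X^\sigma_p$ has type $\epsilon$ and $g\in\cK_\epsilon$, then
\begin{equation}\label{eq:loc}
\|f\|_{2\sigma,p}\lesssim\|f\|_{\sigma,p}\lesssim\|\min(1,e^{-\sigma\delta})\,pf^\sharp\|_{L^2}\;,\qquad\|g\|_{-\sigma}\lesssim\|g\|_0\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ have type $0$, and let $d=-\delta(w_0)$ be large. Let $G$ be $\mathcal B\bar c_{w_0}$, cut off smoothly outside the disc of radius $\varepsilon d$ around $w_0$. For small $\varepsilon$ the support of $G$ avoids $\Omega$, and $e^{-k^2/2t}\bar\partial G=O(e^{-cd^2})$. Apply \eqref{eq:dbar} with $\varsigma=0$, and use Lemma~\ref{lem:V}(ii) to compare $V$ with $V(w_0)$ in both factors. The part removed by the cutoff is a Gaussian tail. For every $q$ we obtain
\begin{equation}\label{eq:out}
|f^\sharp(w_0)|\lesssim e^{-c\delta(w_0)^2}\,\big\|f^\sharp e^{-c\delta_+^2}\br{w-w_0}^{-q}\big\|_{L^2}\;,\qquad w_0\notin\Omega\;.
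\end{equation}
For bounded $d$ this follows directly from the reproducing formula. Integrating \eqref{eq:out} over $w_0$ gives $\|f\|_{2\sigma,p}\lesssim\|f\|_{\sigma,p}$. By \eqref{eq:mult}, this inequality carries over to the types $\pm$. The second inequality in \eqref{eq:loc} then follows from
\[
e^{-\sigma\delta}\le\varepsilon e^{-2\sigma\delta}+C_\varepsilon\min(1,e^{-\sigma\delta})\;.
\]

Next let $g$ be as in Lemma~\ref{lem:complex}(i). For $w\in\Omega$ take $w_1=w-\delta(w)-1$. By Lemma~\ref{lem:V}(ii), for every $q$,
\[
|g^\sharp(w)|\lesssim e^{-c\delta(w)^2}\sup_{w'\in\Gamma}\br{w-w'}^{-q}|g^\sharp(w')|\;.
\]
With the reproducing formula at $w'$, this gives $\|g\|_{-2\sigma,p}\lesssim\|g\|_{-\sigma,p}$. It applies to $g\in\cK_0$, and to $(D^{\pm1/2})^Tg$ for $g\in\cK_\pm$. By the transpose of \eqref{eq:mult}, we have $\|g\|_{-2\sigma}\lesssim\|g\|_{-\sigma}$ on each $\cK_\epsilon$. These norms are finite on $L^2(I)$, and $\|g\|^2_{-\sigma}\le\|g\|_0\|g\|_{-2\sigma}$. This proves the last inequality.
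\end{proof}

\subsection{The oblique projection}

\begin{proposition}[Uniform transversality]\label{prop:Pi}
The space $L^2(\R)$ is the direct sum of its functions of type $\pm$ and of $\cK_\mp$. The projection $\Pi_\pm$ onto the first summand satisfies $\Pi_-=\Pi_+^T$. Uniformly in $\Lambda$, the following maps are bounded:
\[
\Pi_\pm:L^2\to L^2\;,\qquad\Pi_\pm:L^2\to X^1\;,\qquad\Pi_\pm:X^1\to X^1\;,\qquad1-\Pi_\pm:X^1\to L^2\;.
\]
\end{proposition}

\begin{proof}
Let $\psi\in L^2(I)$ have type $+$, let $K\ge1$, and put
\[
\chi=D^{-1/2}(A+K)D^{-1/2}\psi\;.
\]
Since $A$ preserves $H_0$, the function $\chi$ has type $-$. Let $\psi_1=D^{-1}\psi$ and $\psi_2=D^{-2}\psi$. From $D^{-1/2}v=vD^{-1/2}-\frac t2D^{-3/2}$ we get
\[
\chi=\psi+(v+K)\psi_1-\tfrac t2\psi_2\;.
\]
As $\psi=t\psi_1'$ and $\psi_1=t\psi_2'$, integration by parts gives
\begin{align*}
\re\int_I\bar\psi\,(v+K)\psi_1&=\frac t2(M+K)|\psi_1(M)|^2-\frac t2\int_I|\psi_1|^2\;,\\
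-\frac t2\re\int_I\bar\psi\,\psi_2&=-\frac{t^2}2\re\big[\bar\psi_1(M)\psi_2(M)\big]+\frac t2\int_I|\psi_1|^2\;.
\end{align*}
The two integrals of $|\psi_1|^2$ cancel, which is special to the exponent $1/2$. We have $t\psi_1(M)=\int_I\psi$ and $t^2\psi_2(M)=\int_I(M-v)\psi$, so the bare mass $M$ drops out as well. We are left with
\begin{equation}\label{eq:key}
\re\int_I\bar\psi\chi=\|\psi\|_0^2+\frac1{2t}\re\Big[\overline{\int_I\psi}\ \int_I(v+K)\psi\Big]\ \ge\ \|\psi\|_0^2-\frac1{8tK}\Big|\int_Iv\psi\Big|^2\;.
\end{equation}

Suppose now that $h\in\cK_+$ and $h-\psi\in\cK_-$. Then $\psi$ is localized on both sides of $\Gamma$. Indeed, Lemma~\ref{lem:loc} gives
\[
\|\psi\|_1+\|\psi\|_2\lesssim\|\psi\|_0\;,\qquad\|\psi\|_{-1}\le\|h\|_{-1}+\|h-\psi\|_{-1}\lesssim\|h\|_0+\|\psi\|_0\;.
\]
The function $v$ has transform $O(\br we^{-k^2/2t})$. This is square integrable against $e^{-2|\delta|}$ uniformly in $\Lambda$, because $\gamma(0)=-L$ is fixed. Hence $|\int_Iv\psi|\lesssim\|h\|_0+\|\psi\|_0$.

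Since $\br w\lesssim\br k\br\delta$, the bounds of Sec.~\ref{sec:coh} give $\|\chi\|_1\lesssim K\|\psi\|_{1,\br\delta}\lesssim K\|\psi\|_0$. The space $\cK_-$ is invariant under conjugation, so $\int_I\bar\psi\chi=\int_I\bar h\chi$, and this is at most $\|h\|_{-1}\|\chi\|_1$ in modulus. Thus \eqref{eq:key} implies
\[
\|\psi\|_0^2\le CK\|h\|_0\|\psi\|_0+CK^{-1}\big(\|h\|_0+\|\psi\|_0\big)^2\;.
\]
Fixing $K$ large, we conclude that $\|\psi\|_0\lesssim\|h\|_0$.

The case $h=0$ shows that $H_+|_I\cap\cK_-=0$. As $\cK_-$ has codimension $N$ in $L^2(I)$, the projection $\Pi_+$ exists. The general case bounds $\Pi_+$ on $\cK_+$, and $\Pi_+$ is the identity on the orthogonal complement of $\cK_+$. So $\Pi_+$ is uniformly bounded on $L^2$, and so is its transpose $\Pi_-$.

By Lemma~\ref{lem:loc}, $1-\Pi_\mp:L^2\to X^{-1}$ is bounded. Transposing bounds $1-\Pi_\pm:X^1\to L^2$. The two remaining bounds follow from the second inequality in \eqref{eq:loc}.
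\end{proof}

\subsection{The resolvent}

From now on $z$ lies in the sector $|\arg(-z)|\le\pi/4$, $|z|\ge K_0$. The constant $K_0$ is large, depending on the weights used but not on $\Lambda$. We write $p_z(w)=|z|+|w|$.

\begin{lemma}\label{lem:res}
On functions of type $0$, the map $\cR_z:X^1_p\to X^1_{pp_z}$ is bounded uniformly in $\Lambda$ and $z$. The same holds for $\cR^\pm_z$ on functions of type $\pm$.
\end{lemma}

\begin{proof}
We have $(Ag)^\sharp(w)-wg^\sharp(w)=\int(w'-w)c^\sharp_{w'}(w)g^\sharp(w')dw'$. Also $|w-z|\gtrsim p_z(w)$ wherever $\delta\ge-|z|/2$. For large $K_0$, every $g\in X^1_{pp_z}$ therefore satisfies
\begin{equation}\label{eq:elliptic}
\|g\|_{1,pp_z}\lesssim\|(A-z)g\|_{1,p}+\big\|\mathbf 1_{\delta\le-|z|/2}\,e^{-\delta}pp_z\,g^\sharp\big\|_{L^2}\;.
\end{equation}
The function $g=\cR_zf$ belongs to $X^1_{pp_z}$, since it differs from $\Op((w-z)^{-1})f$ by a multiple of $c_z$. By Lemma~\ref{lem:loc}, the last term in \eqref{eq:elliptic} is $O(e^{-|z|/2}\|g\|_{1,pp_z})$ and can be absorbed. The claim for $\cR_z^\pm$ follows from \eqref{eq:mult}.
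\end{proof}

\section{Bounds on the determinant}\label{sec:bounds}

\paragraph{Factorization.} Let
\[
B_\pm=\eta_\pm\Pi_\pm\;,\qquad Q_\pm=(1-\Pi_\pm)B_\pm(1+B_\pm)^{-1}\Pi_\pm\;.
\]
We regard $B_\pm$ as operators on $X^1$, where they will be small, and $Q_\pm$ as operators on $L^2$. For $\psi$ of type $+$ we have $(1+\eta_+)\psi=\psi'+Q_+\psi'$, where $\psi'=(1+\Pi_+B_+)\psi$. The same holds for $\chi$ of type $-$. Since $Q_\pm$ takes values in $\cK_\mp$, the cross terms in \eqref{eq:det} vanish. Hence $\cD^2=e^{2\mathcal Y}$, with
\begin{equation}\label{eq:Y}
2\mathcal Y=\tr\log(1+B_+)+\tr\log(1+B_-)+\tr\log(1+Q_-^TQ_+)\;.
\end{equation}
The logarithms are power series. The trace $\tr$ and the transpose act on the function space only, so $\mathcal Y$ is an $n!\times n!$ matrix.

The traces in \eqref{eq:Y} are at first finite-dimensional, being taken modulo the functions that vanish on $I$. On those functions, $Q_\pm$ vanishes and each term of $B_\pm$ acts as a Hilbert--Schmidt Volterra operator. Any trace class product of such terms has trace zero there. Whenever an operator is trace class, we may thus compute its trace on the whole space.

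Finally, $\cD e^{-\mathcal Y}$ squares to $1$, is continuous in $z$, and tends to $1$ at infinity. Therefore $\cD=e^{\mathcal Y}$.

\subsection{The divergent trace}

The only terms of \eqref{eq:Y} that are not trace class on $X^1$ are the first order terms with $|\mathcal J|=1$. They are given by the finite-dimensional trace
\[
\tau(z,\kappa)=\frac t2\sum_\pm\tr_{H_\pm}\big[\Pi_\pm(D-i\kappa)^{-1}\cR^\pm_z\big]\;.
\]
At fixed $\Lambda$, it tends to $0$ as $z\to\infty$. We compare its derivative with an integral along $\Gamma$,
\[
J(z,\kappa)=\frac1{2\pi}\int_\R\frac{dk}{\big(i(k-\kappa)+0\big)\big(\gamma(k)+ik-z\big)}\;.
\]

\begin{lemma}\label{lem:trace}
We have $\displaystyle|\partial_z\tau(z,\kappa)-J(z,\kappa)|\lesssim\frac{\log|z|}{|z|\,(|z|+|\kappa|)}$.
\end{lemma}

\begin{proof}
We treat the sign $+$; the other is identical. We must compute the trace on $X^1$ of
\[
(D-i\kappa)^{-1}D^{1/2}\,\cR_z^2\,D^{-1/2}\Pi_+\;.
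\]
This operator is trace class by \eqref{eq:mult}, \eqref{eq:schatten} and Lemma~\ref{lem:res}. Call an operator \emph{negligible} if it is uniformly bounded from $X^1$ to $X^1_{\br{k-\kappa}p_z^2\br\delta^2}$. By \eqref{eq:schatten}, its trace norm is then at most of order
\begin{equation}\label{eq:layer}
\int\frac{dk}{\br{k-\kappa}(|z|+|k|)^2}\lesssim\frac{\log|z|}{|z|\,(|z|+|\kappa|)}\;.
\end{equation}

We first replace $\cR_z^2$ by $r_2$, where $r_j=\Op(\mathbf 1_\Omega(w-z)^{-j})$. Let $f$ have type $0$, with $\|f\|_{1,p}\le1$, and put $h_j=\cR_z^jf-r_jf$. Then $(A-z)h_j=h_{j-1}$. By Lemmas~\ref{lem:loc} and \ref{lem:res}, $h_j$ is bounded in $X^1_{pp_z^j\br{\delta_-}^2}$, and $h_0=\Op(\mathbf 1_{\C\setminus\Omega})f$ is bounded in $X^1_{p\br\delta^2}$. Apply \eqref{eq:elliptic} to $h_1$ and then to $h_2$, with the extra weight $\min(\br\delta^2,s)$, and let $s\to\infty$. This bounds $h_2$ in $X^1_{pp_z^2\br\delta^2}$, so the replacement is negligible.

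We next replace $\Pi_+$ by $1$. By Proposition~\ref{prop:Pi}, $1-\Pi_+$ is bounded from $X^1$ to $X^1_{\br{\delta_+}^2}$. The operator $r_2$ gains the weight $p_z^2\br{\delta_-}^2$. This replacement is therefore negligible too.

What remains is an integral of rank one operators. By \eqref{eq:kernel}, its trace is
\[
\int_\Omega\frac{\hat h(k-\kappa)}{(w-z)^2}\,dw=\frac1{2\pi t}\int\hat h(k-\kappa)\,g(k)\,dk\;,\qquad g(k)=\frac1{\gamma(k)+ik-z}\;,
\]
where $\hat h$ is the convolution of $(ik+0)^{-1}$ with $(\pi t)^{-1/2}e^{-k^2/t}$. The difference $\hat h-(ik+0)^{-1}$ is the derivative of a locally integrable function that is $O(k^{-2})$ at infinity. Since $|g'|\lesssim(|z|+|k|)^{-2}$, removing the convolution costs at most \eqref{eq:layer}.
\end{proof}

The function $J$ is the boundary value of a Cauchy integral of $g$. The bounds $|g|\lesssim(|z|+|k|)^{-1}$ and $|g'|\lesssim(|z|+|k|)^{-2}$ give, after rescaling $k$ by $|z|$,
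\begin{equation}\label{eq:Jbounds}
|J(z,\kappa)|\lesssim|z|^{-1}(1+|\kappa/z|)^{-3/4}\;,\qquad|J(z,\kappa)-J(z,0)|\lesssim|z|^{-1}|\kappa/z|^{1/2}\;.
\end{equation}
Since $\gamma\ge-L$, we also have, for $r>L$,
\begin{equation}\label{eq:J0}
J(-r,0)=\frac1{2(r-L)}-\frac1\pi\int_0^\infty\frac{dk}{(\gamma(k)+r)^2+k^2}\ \ge0\;.
\end{equation}
We define the field renormalization by
\begin{equation}\label{eq:Z}
Z_\Lambda=\exp\Big(2\int_{L+1}^\infty J(-r,0)\,dr\Big)\;,
\end{equation}
which is finite because $\gamma\le M$. Integrating Lemma~\ref{lem:trace} from $z=-\infty$ gives, for $K\ge K_0$,
\begin{equation}\label{eq:tau}
\tau(-K,0)=\frac12\log Z_\Lambda-\int_{L+1}^KJ(-r,0)\,dr+O\Big(\frac{\log K}K\Big)\;,\qquad\re\tau(-K,\kappa)\le\tau(-K,0)+C\;.
\end{equation}
For the last inequality, use \eqref{eq:J0} and the first bound in \eqref{eq:Jbounds} when $r\le|\kappa|$, and the second bound when $r\ge|\kappa|$.

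\subsection{The remaining terms}

For $\kappa\in\R^n$, set
\[
u_j=1+\frac{|\kappa_j|}K\;,\qquad\hat u_j=\min\Big(u_j,\ \min_{i\ne j}\br{\kappa_i-\kappa_j}\Big)\;,\qquad\varrho_j=u_j^{1/2}\hat u_j^{1/8}\;.
\]

\begin{proposition}\label{prop:bound}
Let $K$ be large, depending on $n$. If all $|z_i+K|<K/2$, then $|\cD|\lesssim e^{n\tau(-K,0)}$. If all $|z_i+K|<K/3$, then
\begin{equation}\label{eq:mainbound}
|\partial_{\mathbf z}\cD_{\pi\pi'}|+K\Big|\partial_{\mathbf z}\cD_{\pi\pi'}-\delta_{\pi\pi'}\prod_i\partial_{z_i}e^{\tau(z_i,\kappa_{\pi(i)})}\Big|\lesssim K^{-n}e^{n\tau(-K,0)}\prod_j\varrho_j^{-1}\;.
\end{equation}
Both bounds are uniform in $\Lambda$, $K$ and $\kappa$.
\end{proposition}

\begin{proof}
We interpolate \eqref{eq:eta} with complex parameters $|s_j|\le\varrho_j$. Multiply each term with $|\mathcal J|\ge2$ by $\prod_{j\in\mathcal J}s_j$. In the term $\mathcal J=\{j\}$, replace $\cR^\pm_z$ by $\cR^\pm_{-K}+s_j(\cR^\pm_z-\cR^\pm_{-K})$. We recover $\eta_\pm$ at $s=(1,\dots,1)$.

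Let $\omega_j=\br{k-\kappa_j}^{-1}(K+|w|)^{-1}$. Using $Ku_j\le K+|k|+|k-\kappa_j|$ and integrating first over $x$, we find
\[
\|\omega_j\|_{L^\infty}\lesssim\frac1{Ku_j}\;,\qquad\|\br{k-\kappa_j}^{1/4}\omega_j\|_{L^2}\lesssim\frac1{\sqrt{Ku_j}}\;,\qquad\Big\|\frac{K\omega_j}{K+|w|}\Big\|_{L^2}\lesssim\frac1{\sqrt K\,u_j}\;.
\]
As $\br{\kappa_i-\kappa_j}\lesssim\br{k-\kappa_i}\br{k-\kappa_j}$, the second bound gives $\|\omega_i\omega_j\|_{L^1}\lesssim(K\varrho_i\varrho_j)^{-1}$ for $i\neq j$.

Combine these bounds with \eqref{eq:mult}, \eqref{eq:schatten}, Proposition~\ref{prop:Pi}, Lemma~\ref{lem:res} and the resolvent identity. The terms of $B_\pm(s)$ with $|\mathcal J|=1$ have Hilbert--Schmidt norm $O(K^{-1/2})$. Those with $|\mathcal J|\ge2$ have trace norm $O(K^{-1})$. Consequently $Q_\pm(s)$ has Hilbert--Schmidt norm $O(K^{-1/2})$. The series \eqref{eq:Y} therefore defines a holomorphic matrix $\mathcal Y(s)$, and
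\[
\mathcal Y(s)=\sum_j\tau(-K,\kappa_j)+\mathcal Y_0(s)+O(K^{-1})\;.
\]
Here $\mathcal Y_0(s)$ is the diagonal matrix with entries $\sum_js_j[\tau(z_{\pi^{-1}(j)},\kappa_j)-\tau(-K,\kappa_j)]$. It is bounded, by Lemma~\ref{lem:trace}, \eqref{eq:Jbounds} and $\varrho_j\le u_j^{3/4}$. Hence the two matrices
\[
\mathcal E(s)=e^{\mathcal Y(s)-\sum_j\tau(-K,\kappa_j)}\qquad\text{and}\qquad K\big(\mathcal E(s)-e^{\mathcal Y_0(s)}\big)
\]
are bounded. By Cauchy's estimate, their $\partial_{\mathbf z}$ derivatives are $O(K^{-n})$.

Suppose that $s_j=0$. Then $\eta_\pm(s)$ is block diagonal according to the value $i$ of $\pi^{-1}(j)$, and the block $i$ does not depend on $z_i$. Products, traces and exponentials preserve this property, so both derivatives vanish. Schwarz's lemma in each $s_j$ now supplies the factor $\prod_j\varrho_j^{-1}$ at $s=(1,\dots,1)$. We conclude with \eqref{eq:tau}.
\end{proof}

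At fixed $K$, the bound \eqref{eq:mainbound} is integrable in \eqref{eq:moments}. Indeed, each of the $n/2$ integration variables carries a factor $u^{-1}\hat u^{-1/4}$. Consider the region where the largest variable has size $2^m$. Its integral is $O(2^{-m/4})$, uniformly in the other variables, and each of the other integrals is $O(m)$. These contributions are summable over $m$.

\section{Removal of the cutoff}\label{sec:limit}

The spaces $X^\sigma_p$ depend on $\Lambda$ through the depth $\delta$, which converges locally uniformly. We say that a sequence $f_\Lambda$ with bounded norms \emph{converges weakly} if $f^\sharp_\Lambda$ converges pointwise. Every bounded sequence has a weakly convergent subsequence.

\begin{lemma}\label{lem:orth}
Let $f_\Lambda$ have type $\epsilon$ and be bounded in $X^1$. Let $g_\Lambda\in\cK_\epsilon$ be bounded in $L^2$. If $f$ and $g$ are weak limits along two possibly different subsequences, then $(f,g)=0$.
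\end{lemma}

\begin{proof}
By Lemma~\ref{lem:loc}, $g_\Lambda$ is bounded in $L^2\cap X^{-1}$. If $\epsilon=\pm$, replace $f_\Lambda$ by $D^{\mp1/2}f_\Lambda$ and $g_\Lambda$ by $(D^{\pm1/2})^Tg_\Lambda$. The kernel bounds behind \eqref{eq:mult} show that this commutes with weak limits and preserves $(f,g)$. They also show that the two new sequences are bounded in dual spaces $X^1_p$ and $X^{-1}_{1/p}$.

In all cases $|g_\Lambda^\sharp|\lesssim\br w^C$; for $\epsilon=\pm$ this follows from \eqref{eq:kernel} with $\sigma'\in\{0,1\}$. By Lemma~\ref{lem:complex}(i) and Lemma~\ref{lem:V}, the limit then satisfies
\[
|\mathcal Bg|\,e^{-\Phi_\infty}\lesssim\br w^C\quad\text{on }\C\;,\qquad\Phi_\infty=k^2/2t-V_\infty\;.
\]
Take $\varsigma=1$ in \eqref{eq:dbar}, with $q$ and $w_0$ fixed, and pass to the limit along the subsequence defining $f$. By Lemma~\ref{lem:V}(iv), every smooth compactly supported $G$ with $Ge^{-\Phi_\infty}$ bounded satisfies
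\[
\Big|\int f^\sharp\,Ge^{-k^2/2t}dw\Big|\lesssim\big\|(\bar\partial G)\,e^{-\Phi_\infty-x_-}\br w^q\big\|_{L^2}\;.
\]
Let $\chi$ be smooth, equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[-\frac14,\infty)$. For a large integer $q'$, a cutoff at infinity extends the last inequality to
\[
G=\chi(x/r)\,(1+w/r)^{-q'}\,\mathcal Bg\;.
\]
Since $\bar\partial G$ is supported in $x\le-r/4$, the right side is $O(r^Ce^{-r/4})$. As $r\to\infty$, the left side tends to $|(f,g)|$ by dominated convergence.
\end{proof}

\begin{proposition}\label{prop:conv}
Let $z$ and $\kappa$ be fixed as in Proposition~\ref{prop:bound}. Then $Z_\Lambda^{-n/2}\cD$ converges as $\Lambda\to\infty$, and $\tau-\frac12\log Z_\Lambda$ converges to a limit $\tau_\infty$.
\end{proposition}

\begin{proof}
\emph{The projections.} Let $P_\epsilon$ be the orthogonal projection of $L^2$ onto the functions of type $\epsilon$. Consider the closed span of all weak limit points of $L^2$-bounded sequences of type $\epsilon$. By Lemma~\ref{lem:orth}, every weak limit point of $P_\epsilon f$ is the orthogonal projection of $f$ onto this span. So $P_\epsilon$ converges weakly to a projection, and hence strongly.

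The self-adjoint operator $P_++P_--1$ has the inverse $\Pi_++\Pi_--1$, which is uniformly bounded by Proposition~\ref{prop:Pi}. The inverse therefore converges strongly, and so does $\Pi_\pm=(P_++P_--1)^{-1}P_\mp$.

\emph{Weak continuity.} Each factor of $B_\pm$ maps weakly convergent sequences to weakly convergent sequences. For the causal multipliers this follows from \eqref{eq:kernel}. For $\Pi_\pm$ on $X^1$, write
\[
(\Pi_\pm f)^\sharp(w)=f^\sharp(w)-\big(f,(1-\Pi_\mp)\bar c_w\big)\;.
\]
The vector $(1-\Pi_\mp)\bar c_w$ converges in $L^2$ and is bounded in $X^{-2}$. Its transform multiplied by $e^\delta$ thus converges in $L^2(dw)$, which is what we need.

For $\cR_z$, two limit points of $\cR_zf_\Lambda$ solve the same first order equation, so they differ by a multiple of $c_z$. By Lemma~\ref{lem:orth}, both annihilate every weak limit point of $(1-P_0)\bar c_z$. By \eqref{eq:out}, $(c_z,(1-P_0)\bar c_z)\ge\frac12$ when $K_0$ is large. The two limit points therefore coincide.

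\emph{The traces.} Identify each $X^1_p$ with a complemented subspace of $L^2(dw)$ by $f\mapsto e^{-\delta}pf^\sharp$, with left inverse $F\mapsto\int e^\delta p^{-1}Fc_w\,dw$. By dominated convergence, the inclusions \eqref{eq:schatten} then converge in Hilbert--Schmidt norm or trace norm, respectively.

Each term of $B_\pm$ is such an inclusion, preceded by a uniformly bounded operator. That operator preserves weak convergence, so its adjoint converges strongly. Hence $B_\pm$ converges in Hilbert--Schmidt norm. In the same way, its terms with $|\mathcal J|\ge2$ converge in trace norm, and $\partial_z\tau$ converges. Since $1-\Pi_\pm:X^1\to L^2$ converges strongly, $Q_\pm$ converges in Hilbert--Schmidt norm.

It remains to treat $\tau$ itself. We have
\[
\tau(-K,\kappa)-\tfrac12\log Z_\Lambda=\int_K^\infty\big[\partial_z\tau(-r,\kappa)-J(-r,0)\big]dr-\int_{L+1}^KJ(-r,0)\,dr\;.
\]
The integrands converge pointwise, and they are dominated by Lemma~\ref{lem:trace}, \eqref{eq:Jbounds} and \eqref{eq:J0}. Thus $\mathcal Y-\frac n2\log Z_\Lambda$ converges.
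\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\paragraph{Convergence and tightness.} Apply Propositions~\ref{prop:bound} and \ref{prop:conv} to \eqref{eq:moments}, and use \eqref{eq:tau}. For a fixed large $K=K(n)$, dominated convergence shows that $Z_\Lambda^{-n/2}\br{\partial_{\mathbf z}O_\beta}_\Lambda$ converges locally uniformly on the polydisc $|z_i+K|<K/3$.

Let $\tilde\phi=Z_\Lambda^{-1/2}(\cN+K)^{-1}\phi\,(\cN+K)^{-1}$. If $\beta$ is a product of $n/2$ disjoint transpositions and all $z_i=-K$, then $Z_\Lambda^{-n/2}\partial_{\mathbf z}O_\beta=\|\tilde\phi\|^n_{\rm HS}$. Different values of $K$ give equivalent norms, so all the moments of $\|\tilde\phi\|_{\rm HS}$ are bounded uniformly in $\Lambda$. This gives tightness and the moment bound in (ii). It also shows that the moments converge along any subsequence on which the laws converge to some $\nu$.

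Two more derivatives in each $z_i$ give the observables with $(\cN-z_i)^{-4}$ in place of $(\cN-z_i)^{-1}$. These are products of traces in which $\tilde\phi$ alternates with the Hilbert--Schmidt operators $(\cN+K)^2(\cN-z_i)^{-4}$. They are thus approximated, uniformly in $\Lambda$, by their truncations to finitely many levels. Their limiting expectations therefore equal their expectations under $\nu$.

These expectations are meromorphic in $z$. Their leading pole coefficients are the expectations of the products of traces $\Tr(\mathbf 1_{\cN=l_1}\phi\,\mathbf 1_{\cN=l_2}\phi\cdots)$, which are consequently the same for all $\nu$. By the first fundamental theorem of invariant theory, these products span the polynomials invariant under the symmetry group $\prod_lU(l)$. Every polynomial has the same expectation as its group average. All limit points therefore have the same moments, which proves (i) and (ii).

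\paragraph{The two-point function at high levels.} Let $J_\infty$ and $J_*$ be the function $J$ with $\gamma$ replaced by $\gamma_\infty$ and by $\vartheta|k|$, respectively. By Lemma~\ref{lem:planar}, $KJ_\infty(Kz,K\kappa)\to J_*(z,\kappa)$ as $K\to\infty$. As in \eqref{eq:J0}, one computes $J_*(-r,0)=\alpha/2r$. From \eqref{eq:tau}, \eqref{eq:Jbounds} and Lemma~\ref{lem:trace} we obtain
\[
N_K:=e^{2\tau_\infty(-K,0)}=K^{-\alpha+o(1)}\;,\qquad\tau_\infty(Kz,K\kappa)-\tau_\infty(-K,0)\to\tau_*(z,\kappa)\;,
\]
where
\[
\tau_*(z,\kappa)=\int_1^\infty\big[J_*(-r,\kappa)-J_*(-r,0)\big]dr+\int_{-1}^zJ_*(z',\kappa)\,dz'\;.
\]
The function $\re\tau_*(-1,\kappa)$ is bounded above. For $s>0$ we have
\begin{equation}\label{eq:scaling}
e^{\tau_*(sz,s\kappa)}=s^{-\alpha/2}e^{\tau_*(z,\kappa)}\;,\qquad e^{\tau_*(z,0)}=(-z)^{-\alpha/2}\;,\qquad\tau_*(\bar z,-\kappa)=\overline{\tau_*(z,\kappa)}\;.
\end{equation}

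In the variable $m=ik$, the integrand of $J_*$ is $(m-i\kappa)^{-1}((1\mp i\vartheta)m-z)^{-1}$ on the half-lines $\pm\im m>0$. Rotate these half-lines to $\arg m=0$ and $\arg m=-3\pi/8$, respectively. This continues $J_*$ in $z$ from the negative axis to the closed upper half-plane minus the origin. The continuation is jointly continuous in $(z,\kappa)$, and it is $O(\br\kappa^{-3/4})$ locally uniformly in $z$. The lower half-plane is treated by symmetry. Consequently
\[
f_z=e^{\tau_*(z,\cdot)}-e^{\tau_*(-1,\cdot)}
\]
is a holomorphic function on $\C\setminus[0,\infty)$ with values in $L^2(d\kappa)$. It has continuous boundary values on both sides of $(0,\infty)$.

Let $G_{ab}=\int|\phi_{ab}|^2d\nu$. Let $\mu_K$ be the measure that puts the mass $K^{-3}N_K^{-1}G_{ab}$ at the point $(|a|/K,|b|/K)$, for all $a,b$. We use \eqref{eq:moments} and \eqref{eq:mainbound} with $n=2$ and $\beta=(12)$, where $\varrho_1\varrho_2\gtrsim u_1^{5/4}$. With Fatou's lemma, they show that $\int(1+x)^{-2}(1+y)^{-2}d\mu_K$ is bounded in $K$. For $z,z'$ near $-1$, they also give
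\begin{equation}\label{eq:twopoint}
\lim_{K\to\infty}\int\frac{36\,d\mu_K(x,y)}{(x-z)^4(y-z')^4}=\frac1{2\pi t^2}\,\partial_z^3\partial_{z'}^3\int f_z(\kappa)f_{z'}(-\kappa)\,d\kappa\;.
\end{equation}
At $z=z'=-1$, the right side is a positive multiple of $\|\partial_z^3f_z\|_{L^2}^2$. By \eqref{eq:scaling}, the continuous function $\partial_z^3f_z$ does not vanish at $\kappa=0$. The limit is thus positive, which proves (iii).

Let $\mu$ be a vague limit point of the $\mu_K$, and consider its Stieltjes transform in both variables, subtracted at $-1$. By \eqref{eq:twopoint} and analytic continuation, it equals $(2\pi t^2)^{-1}\int f_z(\kappa)f_{z'}(-\kappa)d\kappa$, up to terms that are polynomial in $z$ or in $z'$. Such terms do not contribute to the Stieltjes inversion formula. On $(0,\infty)^2$, the measure $\mu$ therefore has the continuous density
\begin{equation}\label{eq:density}
g(x,y)=\frac1{(2\pi)^3t^2}\int h_x(\kappa)\,\overline{h_y(\kappa)}\,d\kappa\;,\qquad h_x=f_{x+i0}-f_{x-i0}\;.
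\end{equation}

\paragraph{A Ward identity.} Let $a,b,c,d$ have four distinct levels. We work at finite cutoff and first take all the $E_e$ distinct. Put $F_e=\phi_{eb}\phi_{bc}\phi_{cd}\phi_{da}$ and $F'_e=\phi_{ab}\phi_{bc}\phi_{cd}\phi_{de}$, so that $F_a=F_a'$. Integrate $\phi_{bc}\phi_{cd}\phi_{da}$ by parts in $\phi_{ba}$, and $\phi_{ab}\phi_{bc}\phi_{cd}$ in $\phi_{ad}$. The difference of the two resulting equations is
\[
(E_b-E_d)\br{F_a}+\lambda\sum_{e\ne a}\br{(\phi^2)_{ae}F_e-(\phi^2)_{ea}F'_e}=0\;.
\]
Let $\mathcal L_{ij}$ be the derivation given by $\mathcal L_{ij}\phi_{pq}=\delta_{pi}\phi_{jq}-\phi_{pi}\delta_{jq}$. Unitary invariance of $d\phi$ gives $\br{\mathcal L_{ij}F}=(E_i-E_j)\br{(\phi^2)_{ji}F}$. The summand above is thus $\br{\mathcal L_{ea}F_e+\mathcal L_{ae}F_e'}/(E_e-E_a)$. Its numerator vanishes identically unless $e\in\{b,c,d\}$. Evaluating these three terms and returning to $E=\cN-M$ by continuity, we obtain
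\begin{equation}\label{eq:ward}
\frac{|b|-|d|}\lambda\br{F_a}+\frac{\br{|\phi_{bc}|^2|\phi_{ad}|^2-|\phi_{ab}|^2|\phi_{cd}|^2}}{|c|-|a|}+\frac{\br{T_b-T_a}}{|b|-|a|}+\frac{\br{T_a-T_d}}{|d|-|a|}=0\;,
\end{equation}
where
\[
T_a=\phi_{aa}\phi_{bc}\phi_{cd}\phi_{db}\;,\qquad T_b=\phi_{bb}\phi_{ac}\phi_{cd}\phi_{da}\;,\qquad T_d=\phi_{dd}\phi_{ab}\phi_{bc}\phi_{ca}\;.
\]
This identity is homogeneous in $\phi$ and involves neither $M$ nor $\Lambda$. It therefore holds for $\nu$.

\paragraph{Non-Gaussianity.} Suppose that the fourth moments of $\nu$ obey Wick's rule. By invariance under diagonal unitary matrices, $F_a$, $T_a$, $T_b$ and $T_d$ then have expectation zero. For indices of distinct levels, \eqref{eq:ward} reduces to
\[
G_{bc}G_{ad}=G_{ab}G_{cd}\;.
\]
Sum this against four test functions of $|a|/K,\dots,|d|/K$ with disjoint compact supports in $(0,\infty)$, and pass to the limit $\mu$. We get
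\[
g(x_2,x_3)\,g(x_1,x_4)=g(x_1,x_2)\,g(x_3,x_4)
\]
for distinct points, and by continuity for all points. In particular $g(1,2)^2=g(1,1)g(2,2)$. By \eqref{eq:density} and the equality case of the Cauchy--Schwarz inequality, $h_1$ and $h_2$ are proportional.

By \eqref{eq:scaling}, $h_2(\kappa)=2^{-\alpha/2}h_1(\kappa/2)$ and $h_1(0)=2i\sin(\pi\alpha/2)\ne0$. As $h_1$ is continuous, proportionality forces $h_1(\kappa/2)=h_1(\kappa)$ for all $\kappa$. So $h_1$ is a nonzero constant, which contradicts $h_1\in L^2(d\kappa)$. This proves (iv) and completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
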